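# Optimal triangular transport for convex free Gibbs laws without uniform convexity or smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jekel proved that the free Gibbs law of a uniformly convex and semi-concave potential is triangularly isomorphic to a free semicircular family. We remove both Hessian bounds. The potential need only be convex and coercive, and it may be non-differentiable and have hard walls. When the means converge, the isomorphism is the large-N limit of the classical optimal triangular maps. Under Jekel's hypotheses these optimal maps converge uniformly on operator-norm balls, which answers his question. For uniformly convex polynomial potentials we obtain a triangular isomorphism of C\*-algebras, with no smallness assumption.

## 1. Introduction

### 1.1 Notation

Put $n=N^2$ and $E_N^m=M_N(\mathbb C)^m_{sa}$, and let $\tau$ be the normalized trace. For self-adjoint tuples write
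$$\langle x,y\rangle=\sum_j\tau(x_jy_j),\quad |x|^2=\langle x,x\rangle,\quad \|x\|_1=\sum_j\tau\big((x_j^2)^{1/2}\big),\quad x^\circ=x-\tau(x)1 .$$
Let $B_R=\{\|x\|_\infty\le R\}$ be the operator-norm ball. Gradients, Hessians and the Wasserstein distance $W_2$ refer to $|\cdot|$. Lebesgue measure is normalized so that $\gamma=e^{-n|x|^2/2}dx$ is the GUE law. We write $H(\mu|\nu)$ for the Kullback–Leibler divergence divided by $n$.

Random tuples *converge in law* if all their non-commutative moments converge in probability to constants. A tracial von Neumann algebra is *embeddable* if it embeds in a matrix ultraproduct. The laws of tuples in $B_R$ in embeddable algebras form a compact set $\Sigma_R$.

Following [J], a sequence of maps $f_N:E_N^k\to E_N^l$ is *approximable* if for all $R,\eta>0$ there is a tuple $P$ of trace polynomials with $\limsup_N\sup_{B_R}|f_N-P|\le\eta$. It then has a limit $f$, with $f(x)\in L^2(W^*(x))^l$ for every embeddable tuple $x$. *Lipschitz* always means Lipschitz for $|\cdot|$, uniformly in $N$.

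A sequence of unitarily invariant functions $u_N$ is *tame* if $\nabla u_N$ is Lipschitz and approximable. It is *regular* if moreover $\nabla^2u_N\ge c>0$. This is Assumption 5.1 of [J] for invariant models, and every law treated in [J] has such a model [J, Remark 5.8]. We often omit the index $N$.

### 1.2 Previous results

* Guionnet and Shlyakhtenko [GS] constructed free monotone transport for small analytic perturbations of the quadratic potential. They showed that it approximates the matrix Brenier maps in $L^2$.
* Dabrowski, Guionnet and Shlyakhtenko [DGS] constructed non-perturbative transport for a class of smooth potentials that are uniformly convex in a stronger sense.
* Jekel [J, Theorem 8.11] constructed, for every regular potential, a triangular W\*-isomorphism witnessing Talagrand's inequality. His maps are not optimal. He asked whether the classical optimal and optimal triangular maps are approximable [J, §1]. See also [BB, §4].
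* Jekel, Li and Shlyakhtenko [JLS] obtained a triangular C\*-isomorphism for smooth potentials close to the quadratic one. Jekel, Nikitopoulos and Parraud [JNP] gave asymptotic expansions of transport maps under related assumptions.
* The equality $\chi=\chi^*$ is known for convex potentials with additional regularity [Da, J20]. In general it fails, by an example of OpenAI; see [J26]. Convergence of matrix Wasserstein distances to the free distance also fails in general [J25].

### 1.3 New results

A **convex potential** is a pair $(V,\Omega)$ with the following properties.

* **(P1)** $V$ is a real function of the law of an embeddable $m$-tuple, continuous on each $\Sigma_R$.
* **(P2)** On each embeddable algebra, $V$ is convex and $V(E_{\mathcal A}x)\le V(x)$ for every trace-preserving conditional expectation $E_{\mathcal A}$. This is the E-convexity of [GJNS].
* **(P3)** $\Omega=\{x:\Lambda(x):=1\otimes1+\sum_jA_j\otimes x_j\ge0\}$ for some $A_j\in M_d(\mathbb C)_{sa}$, possibly all zero. There are $a,b>0$ with $V\ge a\|x\|_1-b$ on $\Omega$.

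Let $X^{(N)}$ have law $\mu_N=Z_N^{-1}1_\Omega\, e^{-nV}dx$ on $E_N^m$.

The inequality in (P2) follows from convexity whenever $\nabla V(y)\in L^2(W^*(y))^m$ for all $y$: use the tangent plane at $y=E_{\mathcal A}x$. Examples of convex potentials include:

* all potentials of [J];
* every convex $V=\tau(p)$, where $p$ is a self-adjoint polynomial tending to infinity on $\mathbb R^m$, such as $\tau((\sum x_j^2)^2)$. Here (P3) follows from (P2) with $\mathcal A=W^*(x_j)$;
* non-smooth potentials such as $\|x\|_1+\|x_1+\dots+x_m\|_1$;
* $V=0$ with $\Omega$ bounded, for instance the uniform measure on $\{\sum x_j^2\le1\}$.

Split the variables into consecutive blocks $x_{[1]},x_{[2]},\dots$. Let $F_j^{(N)}(x_{[<j]},\cdot)$ be the Brenier map from the conditional law of the $j$th block, given the earlier blocks, to GUE. These maps can be chosen jointly measurable [Vi, Corollary 5.22]. Together they form a map $F^{(N)}$, and $S^{(N)}=F^{(N)}(X^{(N)})$ is a GUE tuple. A single block gives the Brenier map. Singleton blocks give the optimal triangular (Knothe–Rosenblatt) map.

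**Theorem A.** *Let $(V,\Omega)$ be a convex potential.*

1. *The centered tuples $(X^{(N)})^\circ$ converge in law to a bounded tuple $X^\circ$. There is a free semicircular family $S$ such that*
$$W^*(X^\circ_1,\dots,X^\circ_j)=W^*(S_1,\dots,S_j)\qquad(1\le j\le m).$$
*In particular $W^*(X^\circ)\cong L(\mathbb F_m)$.*

*Suppose further that $\tau(X^{(N)})\in\mathbb R^m$ converges in probability to a constant. This is automatic if $V$ is strictly convex on $\Omega$ in every embeddable algebra. Then:*

2. *For every choice of blocks, $(X^{(N)},S^{(N)})$ converges in law to a pair $(X,S)$ with $W^*(X_{[\le j]})=W^*(S_{[\le j]})$ for all $j$.*
3. *The normalized entropies of $\mu_N$ converge to $\chi(X)=\chi^*(X)>-\infty$, and*
$$|X-S|^2\le|X|^2+m\log2\pi-2\chi^*(X).$$
4. *For a single block, $(X,S)$ minimizes $|X-S|$ among all couplings of the two laws in embeddable algebras, and $W_2(\mu_N,\gamma)\to|X-S|$.*

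The first two classes of examples are strictly convex. For the second, a polynomial that is affine on a segment is affine on the whole line, which contradicts (P3). Theorem A therefore contains the isomorphism and the Talagrand inequality of [J, Theorem 8.11].

**Theorem B.** *Let $V_1(s,y)$ and $V_2(x,y)$ be regular on $E_N^k\times E_N^l$, where $l\ge0$. Let $T_N(\cdot,y)$ be the Brenier map from $\alpha_y\propto e^{-nV_1(s,y)}ds$ to $\beta_y\propto e^{-nV_2(x,y)}dx$. For all $\rho,\eta>0$ there is a Lipschitz approximable sequence $\widetilde T_N$ with*
$$\limsup_N\ \sup_{|s|,|y|\le\rho}|T_N(s,y)-\widetilde T_N(s,y)|\le\eta .$$
*In particular, for a regular model and any choice of blocks, $F^{(N)}$ and its inverse are approximable.*

**Theorem C.** *Suppose that either*

*(i) $V$ is regular and its limiting gradient satisfies $\nabla V(x)\in C^*(x)^m$ for every embeddable $x$, or*

*(ii) $V$ is a trace polynomial with $\nabla^2V\ge c>0$ on all matrix algebras.*

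*Then the optimal coupling of Theorem A(4) satisfies $C^*(X)=C^*(S)$. Moreover, there is a free semicircular family $S'$ with $C^*(X_1,\dots,X_j)=C^*(S'_1,\dots,S'_j)$ for all $j$.*

All C\*-algebras here are unital. We do not claim optimality among non-embeddable couplings. The Lipschitz bounds of [J] do not extend to Theorem A: the uniform measure on $\{\|x\|_\infty\le1\}$ with $m=1$ gives the arcsine law, whose monotone map to the semicircle law is not Lipschitz.

## 2. Quoted results

We use the following results from [J].

* **(J1)** Approximable maps are closed under linear combinations, multiplication by approximable scalar functions, composition with a Lipschitz approximable outer map, and limits in the seminorms $\limsup_N\sup_{B_R}|\cdot|$. If $f(z,s)$ is Lipschitz and approximable, so is $\int f(z,s)\,d\gamma(s)$. Its limit is $E_{W^*(z)}f(z,S)$, with $S$ semicircular and free from $z$. [§3.4, §4.2]
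* **(J2)** A regular model converges in law to a bounded tuple. Its marginals and its convolutions with scaled GUE laws are regular. [Theorem 5.2, §8.1]
* **(J3)** In a regular model in variables $(s,z)$, the conditional expectation given $z$ of a Lipschitz approximable map is Lipschitz and approximable. [Theorem 5.9]

In (J3) it suffices that the potential $u(s,z)$ be tame and uniformly convex in $s$. Adding a large multiple of $|z|^2$ makes it regular and does not change the conditional laws. Differentiating under the integral then shows that
$$z\mapsto n^{-1}\log\int e^{-nu(s,z)}ds\quad\text{is tame.}\tag{2.1}$$

We also use standard facts about a probability measure $\nu\propto e^{-nu}$ on $E_N^k$ with $\nabla^2u\ge c$. Its mean $\bar x$ satisfies
$$|\bar x|\le\frac{|\nabla u(0)|}{c}+\sqrt{k/c},\qquad \nu\big(|x-\bar x|\ge\sqrt{k/c}+r\big)\le e^{-cnr^2/2}.\tag{2.2}$$
Its covariance is at most $1/(cn)$ (Brascamp–Lieb), and at least $1/(Cn)$ if $\nabla^2u\le C$ (Cramér–Rao).

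For $\kappa\neq0$ and $t>0$ put
$$M^\nu_\kappa(h)=\frac1{\kappa n}\log\int e^{\kappa nh}d\nu,\qquad Q_th(x)=\inf_y\Big[h(y)+\frac{|x-y|^2}{2t}\Big].$$
Since $\nu$ satisfies a logarithmic Sobolev inequality, the hypercontractivity theorem of Bobkov, Gentil and Ledoux [BGL, Theorem 2.1] gives
$$M^\nu_{\kappa+ct}(Q_th)\le M^\nu_\kappa(h)\tag{2.3}$$
for bounded $h$ and for $\kappa$ of either sign.

Finally, we use the thin-shell theorem of Klartag and Lehec [KL]: an isotropic log-concave vector $Y$ in $\mathbb R^p$ satisfies $\operatorname{Var}(|Y|^2)\le Cp$, with $C$ universal.

## 3. Proof of Theorem B

A damped Sinkhorn iteration produces tame convex functions whose gradients transport $\alpha_y$ to $\beta_y$ approximately, on the scale of large deviations. We then show that such a gradient is uniformly close to the Brenier map.

### Step 0: a cutoff

Assume $V_i(0)=0$, $|\nabla V_i(0)|\le C$ and $c\le\nabla^2V_i\le C$, with $c\le1\le C$. Let $\zeta_0:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $R\ge1$ and $z=(s,y)$ put
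$$V_i^R=\zeta V_i+(1-\zeta)\tfrac12|z|^2,\qquad \zeta(z)=\zeta_0\big(D^{-1}\log(|z|/R)\big).$$
We have $|\nabla\zeta|=O(1/(D|z|))$ and $\|\nabla^2\zeta\|=O(1/(D|z|^2))$. So $\nabla^2V_i^R$ is within $O(1/D)$ of $\zeta\nabla^2V_i+1-\zeta$.

Fix $D$ large and replace $c,C$ by $c/2,2C$. Then all the $V_i^R$ are regular with constants $c,C$. They agree with $V_i$ on $\{|z|\le R\}$, and $V_i^R-|z|^2/2$ is bounded uniformly in $N$.

### Step 1: the iteration

Treat $y$ as a parameter. For small $\varepsilon>0$ define
$$\mathcal Lf(x)=\frac\varepsilon n\log\int e^{n(\langle s,x\rangle-f(s))/\varepsilon}ds,\qquad \mathcal Sf=\mathcal L(\mathcal Lf+\varepsilon V_2^R)+\varepsilon V_1^R .$$
Put $L=\sqrt{2C/c}$ and $\mathcal K=\{f:L^{-1}\le\nabla^2f\le L\}$.

As in [CP], the covariance bounds show that $p\le\nabla^2f\le p'$ implies $1/p'\le\nabla^2\mathcal Lf\le1/p$. Hence, for $f\in\mathcal K$ and $\varepsilon\le1/(cL)$,
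$$\frac1L\le\frac1{L+\varepsilon C}+\varepsilon c\le\nabla^2\mathcal Sf\le\frac1{L^{-1}+\varepsilon c}+\varepsilon C\le L .$$

Let $f_0=p|s|^2/2$, where $p>0$ solves $p=\varepsilon+1/p$. For small $\varepsilon$ we have $f_0\in\mathcal K$. Set
$$f_{i+1}=\frac{\mathcal Sf_i+\varepsilon^2f_0}{1+\varepsilon^2}.$$
Each $f_i(\cdot,y)$ lies in $\mathcal K$. By (2.1), each $f_i$ is tame as a function of $(s,y)$.

Now fix $y$ with $|y|\le\rho$ and drop it from the notation. All estimates below are uniform in such $y$. Add constants to $V_1^R$ and $V_2^R$ so that $\alpha^R=e^{-nV_1^R}ds$ and $\beta^R=e^{-nV_2^R}dx$ are probability measures. This changes each $f_i$ only by a constant.

The map $\mathcal S$ is non-expansive in the supremum norm. By the choice of $p$ and Step 0, $\mathcal Sf_0-f_0$ is bounded uniformly in $N$. Thus $f_i$ converges uniformly, at a rate independent of $N$, to some $f\in\mathcal K$ satisfying
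$$\mathcal Sf-f=\varepsilon^2(f-f_0).\tag{3.1}$$
We also have $\nabla f_i\to\nabla f$ uniformly, by the elementary estimate
$$|u|\le\omega\le1\text{ on }\{|s-s_0|\le1\},\quad \|\nabla^2u\|\le L\quad\Longrightarrow\quad|\nabla u(s_0)|\le(2+L)\sqrt\omega .\tag{3.2}$$

### Step 2: $\nabla f$ almost transports $\alpha$ to $\beta$

In this step and the next, $C'$ denotes constants independent of $N$, $R$ and small $\varepsilon$. Put $g=\mathcal Lf+\varepsilon V_2^R$ and
$$\pi(ds,dx)=e^{n(\langle s,x\rangle-f(s)-g(x))/\varepsilon}\,ds\,dx .$$
The second marginal of $\pi$ is $\beta^R$. By (3.1), its first marginal is $\alpha'=e^{n\varepsilon(f-f_0)}\alpha^R$. The conditional law of $x$ given $s$ has a potential with Hessian at least $1/(\varepsilon L)$, and its mean is
$$\bar x(s)=\nabla\mathcal Lg(s)=\nabla f(s)+\varepsilon^2\nabla(f-f_0)(s)-\varepsilon\nabla V_1^R(s).\tag{3.3}$$

We first bound $v=\nabla f(0)$. For small $\varepsilon$ the potential of $\alpha'$ has Hessian at least $c/2$. So (2.2) gives $\int|s|\,d\alpha'\le C'(1+\varepsilon|v|)$. The map $\bar x$ is $L$-Lipschitz, and $\int\bar x\,d\alpha'$ is the mean of $\beta^R$, which is bounded. Evaluating (3.3) at $0$ gives $|v|\le C'(1+\varepsilon|v|)$. Hence $|v|\le C'$ for small $\varepsilon$.

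Fix $0<\kappa_0<K$. Let $|h|\le1$, and suppose that $h$ is Lipschitz on each $|\cdot|$-ball with constants independent of $N,R,\varepsilon$. We claim that, if $R$ is large in terms of $K$, then
$$|M^\beta_\kappa(h)-M^\alpha_\kappa(h\circ\nabla f)|\le\theta:=C_K\sqrt\varepsilon+o_N(1)\qquad(\kappa_0\le|\kappa|\le K).\tag{3.4}$$

Discarding an event of probability $O(e^{-(2K+1)n})$ changes these exponential means by $o_N(1)$. By (2.2) there is a radius $r$, independent of $N,R,\varepsilon$, outside which each of $\alpha,\alpha',\beta,\beta^R$ has mass at most $e^{-(2K+1)n}$. Take $R\ge r+\rho$.

On the ball of radius $r$, the density ratio $\beta^R/\beta$ is $1+o_N(1)$. The ratio $\alpha'/\alpha$ there is $e^{nO_K(\varepsilon)}(1+o_N(1))$, because $f-f_0$ has bounded oscillation on that ball. By (2.2) and (3.3), outside an event of $\pi$-probability $O(e^{-(2K+1)n})$ we have $|s|\le r$ and $|x-\nabla f(s)|\le C_K\sqrt\varepsilon$. Passing from $\beta$ to $\beta^R$, then through $\pi$ to $\alpha'$, and then to $\alpha$, proves (3.4).

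### Step 3: rigidity

Write $T=\nabla\varphi$, with $\varphi(0)=f(0)$. Caffarelli's contraction theorem [Ca, CP], applied in both directions, gives $\varphi\in\mathcal K$. Comparing means gives $|T(0)|\le C'$.

Put $u=f-\varphi$ and $w=\varphi^*-f^*$, where $*$ is the Legendre transform. Young's inequality gives
$$w(\nabla f(s))=\varphi^*(\nabla f(s))-\langle s,\nabla f(s)\rangle+f(s)\ge u(s).$$
On the other hand,
$$w(Ts)=\inf_z\big[u(z)+\varphi(z)-\varphi(s)-\langle Ts,z-s\rangle\big]\le Q_{1/L}u(s).$$
Let $\bar u,\bar w$ be the truncations of $u,w$ to $[-1,1]$. Truncation is increasing and 1-Lipschitz, so both inequalities hold for $\bar u,\bar w$. The functions $f^*,\varphi^*$ lie in $\mathcal K$ and have bounded gradients at $0$, so (3.4) applies to $\bar w$.

Put $\sigma=c/L$, $\kappa_0=\sigma/2$ and $K=(J+\frac12)\sigma$, with $J$ a large integer. Let $\kappa\in\sigma(\mathbb Z+\frac12)$ satisfy $-K\le\kappa<K$. By (3.4), $T_\#\alpha=\beta$ and (2.3),
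$$M^\alpha_{\kappa+\sigma}(\bar u)\le M^\alpha_{\kappa+\sigma}(\bar w\circ\nabla f)\le M^\alpha_{\kappa+\sigma}(\bar w\circ T)+\theta\le M^\alpha_{\kappa+\sigma}(Q_{1/L}\bar u)+\theta\le M^\alpha_\kappa(\bar u)+\theta .$$
Summing over $\kappa$ gives $M_K^\alpha(\bar u)\le M^\alpha_{-K}(\bar u)+(2J+1)\theta$.

Let $|s_0|\le\rho+1$. The ball of radius $1/K$ about $s_0$ has $\alpha$-measure at least $e^{-C'n\log K}$, and $\bar u$ is $C'$-Lipschitz on it. Therefore
$$M^\alpha_{-K}(\bar u)-\frac{C'\log K}K\le\bar u(s_0)\le M_K^\alpha(\bar u)+\frac{C'\log K}K .$$
Since $u(0)=0$, it follows that
$$\sup_{|s|\le\rho+1}|\bar u|\le \frac{2C'\log K}{K}+(2J+1)\theta .$$

Choose $J$ large, then $R$ large, then $\varepsilon$ small. For large $N$ the right side is then as small as we wish, so $u=\bar u$ on this ball. By (3.2), $|\nabla f-T|\le\eta/2$ on $\{|s|\le\rho\}$. We may thus take $\widetilde T=\nabla_sf_i$ with $i$ large.

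For the last assertion of the theorem, apply this result to the marginals, which are regular by (J2). The inverse of $F^{(N)}$ is a finite composition of conditional Brenier maps. The approximation property just proved is preserved by composition: first choose the Lipschitz approximant of the outer map, then approximate the inner map. ∎

## 4. Approximating a convex model by regular models

Fix a convex potential. Choose $r>0$ with $B_r\subset\Omega$, and enlarge $b$ so that $V+|x|^2\le b$ on $B_r$.

**Lemma 4.1.** *There is $R\ge r$ with $\mu_N(B_R)\to1$. All moments of $\|X^{(N)}\|_\infty$ are bounded in $N$.*

*Proof.* The second claim follows from the first by Borell's lemma for log-concave measures.

We begin with a bound on $\|X^{(N)}\|_1$. Since $\operatorname{vol}B_3\ge\gamma(B_3)\to1$, we have $Z_N\ge e^{-bn}\operatorname{vol}B_r\ge e^{-Cn}$. The set $\{\|x\|_1\le1\}$ is the polar of $B_1$, so Santaló's inequality bounds its volume by $e^{Cn}$. Hence $\int e^{-na\|x\|_1/2}dx\le e^{Cn}$. By (P3), $\mu_N(\|x\|_1>K)\le e^{n(C-aK/2)}$.

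Let $Y$ be $\pm X_j^{(N)}$ plus an independent GUE matrix. It suffices to bound the largest eigenvalue of $Y$. Its law has a smooth positive density $e^{-nw}$, with $w$ convex and invariant. For some $K$ we have $\|Y\|_1\le K-1$ with probability tending to one.

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $Y$, and set
$$h=\tfrac12(1+\tanh),\qquad \kappa=\min_{[-2K,2K]}h',\qquad\theta=\kappa/32,\qquad R_0=2K+2/\theta .$$
We use a barrier as in [BSS]. Define $z=z(Y)>\lambda_1$ by $\tau((z-Y)^{-1})=\theta$, and put $f_i=(z-\lambda_i)^{-1}\le\theta N$. The derivatives $\partial z/\partial\lambda_i=f_i^2/\sum_lf_l^2$ are positive and sum to one. Define
$$\Phi(Y)=(z-Y)^{-1}-\theta-\tfrac\theta4\big(h(Y)-\tau h(Y)\big),\qquad \zeta(Y)=[z-R_0]\,[K-\|Y\|_1],$$
where $[\cdot]$ denotes truncation to $[0,1]$. Where $\zeta>0$, at least half of the eigenvalues lie in $[-2K,2K]$. We establish two facts on that set.

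*First, $\langle\nabla w,\Phi\rangle\ge0$.* The last $\lceil N/2\rceil$ of the $f_i$ are at most $\theta/2$. For $1\le k<N$, let $p\ge\theta$ be the average of $f_1,\dots,f_k$. The average of the remaining $f_i$ is at most $p/2+\theta/4\le p-\theta/4$. The corresponding averages of $h(\lambda_i)$ differ by at most $1$.

So the average of the first $k$ diagonal entries of $\Phi$, in the eigenbasis of $Y$, is at least the average of the others. Since $\tau\Phi=0$, all partial sums of these entries are nonnegative. The partial derivatives of a symmetric convex function are ordered like its arguments. Summation by parts now gives the claim.

*Second, $\operatorname{div}\Phi\le1-\theta^2n$.* The divergence of a spectral map $Y\mapsto g(Y)$ is the sum of the divided differences of $g$ over all ordered pairs of eigenvalues. For fixed $z$, the resolvent contributes $\sum_{i,l}f_if_l=\theta^2n$. The dependence of $z$ on $Y$ contributes $-\sum_i f_i^2\,\partial z/\partial\lambda_i\le0$. The last term of $\Phi$ contributes at most $1-\theta\kappa n/16=1-2\theta^2n$.

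For fixed $N$ the field $\zeta\Phi$ is bounded and Lipschitz, and $|\langle\nabla\zeta,\Phi\rangle|\le2\|\Phi\|_\infty\le CN$. Integration by parts gives
$$0\le n\,\mathbb E[\zeta\langle\nabla w,\Phi\rangle]=\mathbb E\operatorname{div}(\zeta\Phi)\le(1-\theta^2n)\,\mathbb E\zeta+CN .$$
Thus $\mathbb E\zeta\to0$, and $\lambda_1<z\le R_0+1$ with probability tending to one. ∎

Fix this $R$, put $\Omega_R=\Omega\cap B_R$, and let $\mu^R$ be $\mu_N$ conditioned on $B_R$. For $\delta,t\in(0,1]$ define
$$q(x)=\tfrac\delta2|x^\circ|^2+\tfrac{\delta^2}2|\tau(x)|^2,\qquad U=\begin{cases}V+q&\text{on }\Omega_R,\\+\infty&\text{elsewhere,}\end{cases}\qquad W=Q_tU .$$
Here $W$ is computed separately on each $E_N^m$.

**Lemma 4.2.** *The sequence $W$ is regular, $\nabla^2W\le1/t$, and $W-q/2$ is convex.*

*Proof.* Put $A=\nabla^2q\le1$. The standard Hessian bounds for a Moreau envelope give
$$A/2\le A(1+tA)^{-1}\le\nabla^2W\le1/t .$$
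Also $\nabla W(x)=(x-J_Nx)/t$, where $J_Nx$ minimizes
$$\Psi(x,y)=V(y)+q(y)+|x-y|^2/2t$$
over $y\in\Omega_R$. It remains to show that $J_N$ is approximable.

Let $x$ be a tuple in an embeddable algebra $M$. The set $\Omega_R(M)$ is convex and complete for $|\cdot|$, and $\Psi(x,\cdot)$ is continuous and uniformly convex on it. So there is a unique minimizer $y(x)$. The expectation $E_{W^*(x)}$ preserves $\Omega_R$ and, by (P2), does not increase $\Psi(x,\cdot)$. Hence $y(x)\in W^*(x)^m$, and it does not depend on $M$.

Next let $M$ be an ultraproduct of algebras $M_{N_i}(\mathbb C)$. We show that every $y\in\Omega_R(M)$ lifts to matrices in $\Omega_R$. Start with a lift $y_i\in B_R$. There are $\varepsilon_i\to0$ along the ultrafilter such that the spectral subspace of $\Lambda(y_i)$ for $(-\infty,-\varepsilon_i)$ has dimension $o(N_i)$. This subspace lies in $\mathbb C^d\otimes\mathcal H_i$ for some $\mathcal H_i$ of dimension $o(N_i)$. Let $p_i$ project onto $\mathcal H_i^\perp$. Then $\Lambda(p_iy_ip_i)\ge-\varepsilon_i$, so $p_iy_ip_i/(1+\varepsilon_i)$ is the required lift.

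By this lifting and (P1), if $x=(x_i)$ in $M$, then $(J_{N_i}x_i)$ minimizes $\Psi(x,\cdot)$. It therefore equals $y(x)$.

Fix $R',\eta>0$. For each law in $\Sigma_{R'}$, realized by $x$, choose a polynomial tuple $P$ with $|P(x)-y(x)|<\eta$. This law has a neighborhood on which $|P(x')-J_Nx'|<\eta$ for all matrix tuples $x'\in B_{R'}$. Otherwise an ultraproduct of counterexamples would contradict the previous paragraph.

Cover $\Sigma_{R'}$ by finitely many such neighborhoods and patch the polynomials with a partition of unity. By Stone–Weierstrass, the partition functions are uniform limits of scalar trace polynomials. ∎

**Lemma 4.3.** *Let $\nu\propto e^{-nU}$ and $\mu'\propto e^{-nW}$ be probability measures. For small $t$, with $C$ independent of $\delta$ and $t$,*
$$\limsup_NH(\nu|\mu')\le C\sqrt t,\qquad\limsup_NH(\mu_N|\mu')\le C(\delta^2+\sqrt t).$$

*Proof.* Write $Z(u)=\int e^{-nu}$. Let $\gamma_t$ be GUE scaled by $\sqrt t$, and put $\theta=3\sqrt t/r$. Then $\gamma_t(B_{\theta r})\ge\frac12$ for large $N$. By symmetry of $B_{\theta r}$,
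$$\gamma_t(v+B_{\theta r})\ge\tfrac12e^{-n|v|^2/2t}\quad\text{for all }v .$$
For $z\in B_{\theta r}$, convexity and $U\ge-b$ give $U((1-\theta)y+z)\le U(y)+2\theta b$. Taking $y=J_Nx$ and $v=(1-\theta)(y-x)$, we obtain
$$(e^{-nU}*\gamma_t)\big((1-\theta)x\big)\ge\tfrac12e^{-2\theta bn}e^{-nW(x)} .$$
Integrating in $x$ gives
$$n^{-1}\log\frac{Z(W)}{Z(U)}\le2\theta b-m\log(1-\theta)+o(1)\le C\sqrt t+o(1).\tag{4.1}$$
Since $W\le U$, the first claim follows.

For the second claim, put $\ell(u)=n^{-1}\log\int e^{-nu|x^\circ|^2/2}d\mu^R$. Then $\ell''(u)=\frac n4\operatorname{Var}(|x^\circ|^2)$, with the variance taken under the tilted measure. That measure is log-concave, unitarily invariant and supported in $B_R$.

Unitary conjugation acts irreducibly on traceless Hermitian matrices. So each $x_j^\circ$ is a multiple of an isotropic log-concave vector in dimension $n-1$. The thin-shell theorem gives $\operatorname{Var}(|x_j^\circ|^2)\le CR^4/(n-1)$. Hence $\ell''\le C$, and
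$$\ell(\delta)+\frac\delta2\int|x^\circ|^2d\mu^R\le C\delta^2.\tag{4.2}$$

We have $W-V\le q$ on $\Omega_R$, and $W-V\le2b+|x|^2/2t$ on $\Omega$. Lemma 4.1 therefore gives $\int(W-V)\,d\mu_N\le\int q\,d\mu^R+o(1)$. Also $Z(U)\le Z_Ne^{n\ell(\delta)}$. Insert these bounds, (4.1) and (4.2) into
$$H(\mu_N|\mu')=\int(W-V)\,d\mu_N+n^{-1}\log\frac{Z(W)}{Z_N}.$$
The scalar part of $q$ contributes at most $mR^2\delta^2/2$, and the claim follows. ∎

Thus a relative entropy of order $\delta^2$ buys convexity of order $\delta$ in the traceless directions. The next section uses this gap.

## 5. Proof of Theorem A

**Lemma 5.1.** *Let $\beta\propto e^{-nu}$, where $A\le\nabla^2u\le C$ for a positive definite operator $A$. Let $\alpha$ be absolutely continuous with finite second moment, and let $T$ be the Brenier map from $\alpha$ to $\beta$. If $T'\in L^2(\alpha)$ is the gradient of a convex function, then*
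$$\tfrac12\int\langle A(T-T'),T-T'\rangle\,d\alpha\le H(T'_\#\alpha\,|\,\beta).$$

*Proof.* The measures $\beta_s=((1-s)T+sT')_\#\alpha$ form a generalized geodesic. Along it $\int\rho\log\rho$ is convex [AGS, Proposition 9.3.9]. Together with the convexity of $u$, this gives
$$0\le H(\beta_s|\beta)\le sH(\beta_1|\beta)-\tfrac{s(1-s)}2\int\langle A(T-T'),T-T'\rangle\,d\alpha .$$
Divide by $s$ and let $s\to0$. ∎

### The basic estimates

Fix the blocks and take $t=\delta^4$, so that $\limsup_NH(\mu_N|\mu')\le C\delta^2$. Let $\mu_{j,y}$ and $\mu'_{j,y}$ be the conditional laws of the $j$th block given $x_{[<j]}=y$. Let $F'_j(y,\cdot)$ be the Brenier map from $\mu'_{j,y}$ to $\gamma$. Let $G_j(y,\cdot)$ and $G_j'(y,\cdot)$ be the inverses of $F_j(y,\cdot)$ and $F'_j(y,\cdot)$. By Lemma 4.2 and Theorem B, $F_j'$ and $G_j'$ are approximable.

Apply Lemma 5.1 with $\alpha=\mu_{j,y}$, $\beta=\gamma$ and $T'=F_j'$. Since $\gamma=(F'_j)_\#\mu'_{j,y}$, the data-processing inequality gives
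$$\tfrac12\int|F_j-F_j'|^2\,d\mu_{j,y}\le H(\mu_{j,y}|\mu'_{j,y}).$$
Apply it again with $\alpha=\gamma$, $\beta=\mu'_{j,y}$ and $T'=G_j$. By Prékopa's theorem, the potential of $\mu'_{j,y}$ minus $q/2$ is convex. Hence
$$\tfrac\delta4\int|(G_j-G_j')^\circ|^2\,d\gamma\le H(\mu_{j,y}|\mu'_{j,y}).$$
Average over $y$ under $\mu_N$ and use the chain rule for relative entropy. We obtain
$$\begin{aligned}\limsup_N\mathbb E\,\big|S^{(N)}_{[j]}-F_j'(X^{(N)}_{[\le j]})\big|^2&\le C\delta^2,\\ \limsup_N\mathbb E\,\big|\big(X^{(N)}_{[j]}-G_j'(X^{(N)}_{[<j]},S^{(N)}_{[j]})\big)^\circ\big|^2&\le C\delta .\end{aligned}\tag{5.1}$$

Both tuples are bounded in operator norm with probability tending to one. Theorem B is uniform on operator-norm balls, so it applies to them even though their laws are not the reference laws of $F_j'$ and $G_j'$. Consequently, for each $\eta>0$ there are trace polynomials $P_j,\widetilde P_j$ such that, for large $N$, with probability at least $1-\eta$,
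$$\big|S^{(N)}_{[j]}-P_j(X^{(N)}_{[\le j]})\big|\le\eta,\qquad\big|(X^{(N)}_{[j]})^\circ-\widetilde P_j(X^{(N)}_{[<j]},S^{(N)}_{[j]})\big|\le\eta\qquad\text{for all }j.\tag{5.2}$$

### Parts 1 and 2

We use the following observation. Suppose that $Y^{(N)}$ converges in law, and that $Y^{(N)}$ and $Z^{(N)}$ lie in a fixed ball $B_{R'}$ with probability tending to one. Suppose also that $Z^{(N)}$ is approximated by trace polynomials in $Y^{(N)}$, as in (5.2). Then $(Y^{(N)},Z^{(N)})$ converges in law. Indeed, truncating the approximants to $B_{R'}$ by functional calculus does not increase the error, and moments are $|\cdot|$-Lipschitz on $B_{R'}$.

With a single block and $Y^{(N)}=S^{(N)}$, this shows that $(X^{(N)})^\circ$ converges in law.

Now take singleton blocks and $\eta=2^{-i-2}$, $i\ge1$. A union bound and a diagonal argument give a norm-bounded sequence of sample points with two properties. The centered $X$-coordinates and the $S$-coordinates each have their correct limiting law. For each $i$, (5.2) holds for all large $N$. In the ultraproduct we get
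$$S_j\in W^*(X_1,\dots,X_j),\qquad X_j\in W^*(X_1,\dots,X_{j-1},S_j).$$
Induction on $j$ proves part 1.

If $\tau(X^{(N)})$ converges, the observation shows inductively that $(X^{(N)}_{[\le j]},S^{(N)})$ converges in law, for any blocks. Passing to the limit in (5.2) proves part 2.

### Convergence of the means for strictly convex $V$

Fix $\eta>0$. By an ultraproduct argument there is $\kappa>0$ such that
$$V\big(\tfrac{x+y}2\big)\le\tfrac12V(x)+\tfrac12V(y)-\kappa$$
for all matrix tuples $x,y\in\Omega_R$ with $|x-y|\ge\eta$. The Prékopa–Leindler inequality then gives $\mu^R(\Gamma)\mu^R(\Gamma')\le e^{-2\kappa n}$ for any two sets at distance at least $\eta$.

Fix $\delta<\kappa/(mR^2)$ and let $t$ vary. Lemma 5.1 with $T'=\mathrm{id}$, together with Lemma 4.3, gives $\limsup_NW_2(\nu,\mu')^2\le C\sqrt t/\delta^2$. By (J2), $\tau(x)$ converges in probability under each $\mu'$. Letting $t\to0$, we see that it also converges in probability under $\nu$, to some constant $e$.

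Since $d\nu/d\mu^R\le e^{\kappa n}$, we have $\mu^R(|\tau(x)-e|\le\eta)\ge\frac12e^{-\kappa n}$ for large $N$. Therefore $\mu^R(|\tau(x)-e|\ge2\eta)\to0$. As $\eta$ is arbitrary, $\tau(X^{(N)})$ converges in probability to a constant.

### Part 3

Let $\rho_N$ be the density of $\mu_N$. The normalized entropy is $h_N=\frac m2\log2\pi-n^{-1}\int\rho_N\log\rho_N$. It is bounded below because $\rho_N\le e^{Cn}$.

Every microstate space of $X$ with cutoff $R$ has probability tending to one. Split the entropy according to this event, and use the Gaussian maximum-entropy bound on its complement. This gives $\limsup h_N\le\chi(X)$. Moreover $\chi(X)\le\chi^*(X)$ by [BCG].

For the reverse inequality, take $t=\delta^4$ again. Let $\xi_s$ and $\xi_s'$ be the gradients of the potentials of $\mu_N*\gamma_s$ and $\mu'*\gamma_s$. Evaluate both at $X^{(N)}+\sqrt s\,G$, where $G$ is an independent GUE tuple, and put $I_N(s)=\mathbb E|\xi_s|^2$. The classical de Bruijn identities give
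$$h_N=\frac m2\log2\pi e+\frac12\int_0^\infty\Big(\frac m{1+s}-I_N(s)\Big)ds,\qquad\int_0^\infty\mathbb E|\xi_s-\xi_s'|^2ds\le2H(\mu_N|\mu').$$
The entropy $\chi^*(X)$ is given by the first formula with $I_N(s)$ replaced by $\Phi^*(s)=|\zeta_s|^2$. Here $\zeta_s=s^{-1/2}E_{W^*(X_s)}\widehat S$ is the conjugate system of $X_s=X+\sqrt s\,\widehat S$, and $\widehat S$ is semicircular and free from $X$.

Put
$$D_N(s)=I_N(s)-\mathbb E|\xi_s-\xi_s'|^2=2s^{-1/2}\,\mathbb E\langle G,\xi_s'\rangle-\mathbb E|\xi_s'|^2 .$$
By (J2), $\xi_s'$ is Lipschitz and approximable. Let $g_s$ be its limit. Asymptotic freeness gives
$$D_N(s)\to2\langle\zeta_s,g_s(X_s)\rangle-|g_s(X_s)|^2\le\Phi^*(s).$$

We have $D_N(s)\le I_N(s)\le m/s$. We also have $D_N(s)\le2n^{-1}\mathbb E\operatorname{div}\xi_s'\le2m/t$, since convolution preserves the Hessian upper bound. So $D_N(s)-m/(1+s)$ has an integrable majorant independent of $N$. The reverse Fatou lemma gives $\liminf h_N\ge\chi^*(X)-C\delta^2$. Letting $\delta\to0$ proves $h_N\to\chi(X)=\chi^*(X)$.

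Finally, apply Lemma 5.1 to each $\mu_{j,y}$ with $\beta=\gamma$ and $T'=\mathrm{id}$. The chain rule gives
$$\mathbb E|X^{(N)}-S^{(N)}|^2\le2H(\mu_N|\gamma)=\mathbb E|X^{(N)}|^2+m\log2\pi-2h_N .$$
Letting $N\to\infty$ proves part 3.

### Part 4

Take a single block. Let $\nabla\varphi_N$ be the Brenier map from $\gamma$ to $\mu'$, with $\varphi_N(0)=0$, and put $\psi_N=\varphi_N^*$. Both gradients are Lipschitz and approximable, and $\psi_N(0)=-\varphi_N(\nabla\psi_N(0))$ converges. Integrating along rays shows that $\varphi_N$ and $\psi_N$ converge uniformly on operator-norm balls to continuous functions $\varphi,\psi$ of the law.

It follows that $\varphi(s)+\psi(x)\ge\langle s,x\rangle$ in every embeddable algebra. Equality holds at $(S,X')$, where $X'=(\lim\nabla\varphi_N)(S)$. The tuple $X'$ is bounded by (J2) and lies in $W^*(S)=W^*(X)$. By (5.1), $|(X-X')^\circ|\le C\sqrt\delta$.

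Let $(\widetilde X,\widetilde S)$ be any embeddable coupling. Let $\widetilde X'$ be the image of $X'$ under $W^*(X)\cong W^*(\widetilde X)$. Semicircular variables are traceless, so
$$\langle\widetilde S,\widetilde X\rangle-C\sqrt\delta\le\langle\widetilde S,\widetilde X'\rangle\le\varphi(S)+\psi(X')=\langle S,X'\rangle\le\langle S,X\rangle+C\sqrt\delta .$$
Letting $\delta\to0$ proves optimality. Also $W_2(\mu_N,\gamma)^2=\mathbb E|X^{(N)}-S^{(N)}|^2\to|X-S|^2$, by part 2 and Lemma 4.1. ∎

## 6. Proof of Theorem C

The semigroup regularization in the next lemma is the one used by Jekel and Landry [JL] for operator-norm Lipschitz elements. The Maurey–Pisier argument lets us start from a Lipschitz bound in $|\cdot|$ instead.

**Lemma 6.1.** *Let $g$ be the limit of an $L$-Lipschitz approximable sequence $g_N:E_N^k\to E_N^1$, and let $S$ be a free semicircular family. Then $g(S)\in C^*(S)$, and for $0<\theta<1$,*
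$$\|g(S)\|_\infty\le CL\theta+C_\theta\,|g(S)| ,$$
*where $C$ is universal and $C_\theta$ depends only on $\theta$.*

*Proof.* Let $G,G'$ be independent GUE tuples, and put $G_\theta=G\cos\theta+G'\sin\theta$. For a unit vector $v\in\mathbb C^N$, the function $u(x)=v^*g_N(x)v$ is $L\sqrt N$-Lipschitz. We have
$$u(G_\theta)-u(G)=\int_0^\theta\langle\nabla u(G_r),\dot G_r\rangle\,dr,$$
where $\dot G_r$ is a GUE tuple independent of $G_r$. Jensen's inequality gives $\mathbb Ee^{\lambda(u(G_\theta)-u(G))}\le e^{\lambda^2\theta^2L^2/2N}$.

A union bound over a $\frac14$-net of the sphere shows that $\|g_N(G_\theta)-g_N(G)\|_\infty\le CL\theta$ with probability tending to one. In the limit, $\|g(S_\theta)-g(S)\|_\infty\le CL\theta$, where $S_\theta$ is the corresponding rotation of $S$ with a free copy.

Let $g(S)=\sum_ia_i$ be the Wick expansion in $L^2$. Each $a_i$ is a polynomial in $S$, and $\|a_i\|_\infty\le(i+1)|a_i|$ by [Bo]. Therefore
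$$E_{W^*(S)}\,g(S_\theta)=\sum_i(\cos\theta)^ia_i$$
lies in $C^*(S)$ and has norm at most $C_\theta|g(S)|$. It is within $CL\theta$ of $g(S)$ in norm. ∎

Let $\mathcal P$ be the class of tuples $g(S)$, where $S$ is any finite semicircular family and $g$ is the limit of a Lipschitz approximable sequence. Call a Lipschitz approximable map *good* if its limit sends every $Y\in\mathcal P$ to a tuple in $C^*(Y)$.

**Lemma 6.2.** *Good maps are closed under:*

*(a) linear combinations and composition;*

*(b) integrating some of the variables against $\gamma$;*

*(c) limits as in (J1), provided the maps and their limit have a common Lipschitz bound;*

*(d) conditional expectation given $z$, for a potential $u(s,z)$ that is tame, is uniformly convex in $s$, and has a good gradient.*

*Proof.* Part (a) holds because Lipschitz approximable maps preserve $\mathcal P$.

For (b), let $\widehat S$ be semicircular and free from $Y$. Then $(Y,\widehat S)\in\mathcal P$, and $E_{W^*(Y)}$ maps polynomials in $(Y,\widehat S)$ to polynomials in $Y$. Now use (J1).

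For (c), Lemma 6.1 upgrades convergence in $|\cdot|$ at $Y=g(S)$ to convergence in norm.

For (d), let $h$ be good. Suppose that $\nabla^2_su\ge c$ and that $\nabla u$ is $C$-Lipschitz. For $\varepsilon<1/C$ consider the Langevin scheme
$$s_0=0,\qquad s_{i+1}=s_i-\varepsilon\nabla_su(s_i,z)+\sqrt{2\varepsilon}\,G_i ,$$
with independent GUE tuples $G_i$. By (a) and (b), $z\mapsto\mathbb Eh(s_i,z)$ is good. The Lipschitz constants $L_i$ of $s_i$ in $z$ satisfy $L_{i+1}\le(1-c\varepsilon)L_i+C\varepsilon$, so $L_i\le C/c$.

Let $\nu_z$ be the conditional law of $s\in E_N^k$. After rescaling, [DK, Theorem 1] gives
$$W_2(\operatorname{law}(s_i),\nu_z)\le(1-c\varepsilon)^i\,W_2(\delta_0,\nu_z)+2(C/c)\sqrt{k\varepsilon}.$$
By (2.2), this can be made small uniformly in $N$ and in bounded $z$. Apply (c). ∎

### Case (i)

Suppose only that $V$ is regular and $\nabla V$ is good. Run the proof of Theorem B with $l=0$, between this model and GUE, in either direction. The cutoffs of Step 0 have good gradients, since these are combinations of $\nabla V$ and the identity with scalar-valued coefficients. By Lemma 6.2(d), every $\nabla f_i$ is good. All the $\nabla f_i$ and the Brenier map are $L$-Lipschitz, with $L$ independent of $R,\varepsilon,i$.

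By Lemma 6.2(c), the Brenier map $T$ from GUE and its inverse are both good. As $X=T(S)\in\mathcal P$, we get $C^*(X)=C^*(S)$. Applying Lemma 6.1 to $g\circ T$ then gives
$$g(X)\in C^*(X)\quad\text{for every Lipschitz approximable }g.\tag{6.1}$$

The marginal potential of the first $j$ variables is regular by (J2). Its gradient is a conditional expectation of components of $\nabla V$, so it is good by Lemma 6.2(d). Hence (6.1) also holds for $(X_1,\dots,X_j)$.

By [J, Theorem 8.11], there are mutually inverse, triangular, Lipschitz approximable maps $\Phi,\Psi$ such that $S'=\Phi(X)$ is semicircular. By (6.1) for the marginals, $S_j'=\Phi_j(X_1,\dots,X_j)$ lies in $C^*(X_1,\dots,X_j)$. By Lemma 6.1, $X_j=\Psi_j(S_1',\dots,S_j')$ lies in $C^*(S'_1,\dots,S'_j)$. This proves case (i).

### Case (ii)

We reduce to case (i). Fix $R$. Choose a real $h\in C_c^\infty(\mathbb R)$ with $h(\lambda)=\lambda$ on $[-R-2,R+2]$. Choose a smooth $g$ that vanishes on $[-R,R]$, with $0\le g''\le1$ everywhere and $g''=1$ outside $[-R-\frac12,R+\frac12]$. Put
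$$\widehat V(x)=V(h(x_1),\dots,h(x_m))+K\sum_j\tau\, g(x_j).$$
Write $h$ as a Fourier integral and apply Duhamel's formula. This shows that the Hessian of $V\circ h$ is bounded by a constant $C$, uniformly in $x$ and $N$. It also shows that $\nabla\widehat V$ is an operator-norm limit of trace polynomials, uniformly on operator-norm balls.

Let $p_j$ be the spectral projection of $x_j$ for $[-R-1,R+1]$. Split a direction $v$ as $v'+v''$, where $v'_j=p_jv_jp_j$. For small $s$ we have $h(x+sv')=h(x)+sv'$. So the Hessian of $V\circ h$ in the direction $v'$ is at least $c|v'|^2$.

The divided differences of $g'$ are nonnegative. They are at least some $\kappa>0$ whenever one argument lies outside $[-R-1,R+1]$. Hence, for $K$ large,
$$\langle\nabla^2\widehat V\,v,v\rangle\ge c|v'|^2-2C|v'||v''|+(K\kappa-C)|v''|^2\ge\tfrac c2|v|^2 .$$
Thus $\widehat V$ satisfies (i), and it equals $V$ on $B_R$.

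Both models have scalar means. By (2.2) and the operator-norm concentration bound [J, Lemma 2.12], both give $B_R$ probability tending to one, provided $R$ is large in terms of $c$, $m$ and $|\nabla V(0)|$ alone. For such $R$ they have the same limit law, and $H(\mu_N|\widehat\mu_N)\to0$. By Lemma 5.1, their Brenier maps to GUE differ by $o(1)$ in $L^2(\mu_N)$. So the limiting optimal couplings also agree, and case (i) applies. ∎
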